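\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\mcW}{\mathcal{W}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Contractible Banach algebras of infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is an old question whether every contractible Banach algebra is finite-dimensional. Gal\'e, Ransford and White asked the same about reflexive amenable Banach algebras. We answer both questions negatively with one example. For each $1<p<4/3$, the group algebra of an infinite free product of groups of order two has a completion which is simple, contractible and, as a Banach space, a quotient of $\ell^{p}$. Its diagonal is a norm limit of conjugation averages. We also show that every separable Banach algebra embeds isometrically in a contractible one.
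\end{abstract}

\maketitle

\section{Introduction}

A Banach algebra $A$ is {\em contractible} if every bounded derivation from $A$ into a Banach $A$-bimodule is inner. It is {\em amenable} (\cite{Johnson}) if this holds for dual bimodules. Finite direct sums of full matrix algebras are contractible, and it has been asked since the 1970's whether there are any other examples (see \cite{Helemskii}, \cite[Chapter 4]{Runde}). There are none with the approximation property (\cite{Taylor,Selivanov}, \cite[\S 4.1]{Runde}). Paulsen and Smith (\cite{PS}) showed that there are none among the closed algebras of Hilbert space operators, and Ozawa (\cite{Ozawa}) extended this to operators on Banach spaces with the uniform approximation property.

A companion question, due to Gal\'e, Ransford and White (\cite{GRW}), is whether an amenable Banach algebra which is reflexive as a Banach space must be finite-dimensional. The answer is yes when the underlying space is a Hilbert space (\cite{GLW}), and also under various hypotheses on the irreducible modules or the maximal left ideals (\cite{GRW,Johnson2,Zhang,Runde2}). To our knowledge, both questions have remained open in general. We settle them together: {\em there is a simple, separable, infinite-dimensional, contractible Banach algebra whose norm is uniformly convex.}

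Our construction has a parallel in the fixed-point theorem of Lau and Paterson (\cite[Theorem 7]{LP}). Their idea is to look for an invariant {\em operator} rather than an invariant point. A net that satisfies Reiter's condition for an action of a group $G$ on a Banach algebra produces, on every module, an operator $T_{0}$ with
\begin{equation}\label{eq:fixed}
T_{g}T_{0}T_{g^{-1}}=T_{0}\qquad (g\in G).
\end{equation}
Reiter's condition is measured here in the norm of the algebra, so $G$ need not be amenable. In the present paper, we first fix a sequence of conjugation averages on a non-amenable group. We then construct an algebra norm in which these averages satisfy Reiter's condition with {\em summable} errors. Where \cite{LP} has a weak$^{*}$ limit, we have a norm limit, and this limit is a diagonal for the algebra. None of the results of \cite{LP} is needed in the proofs. We now outline the paper.

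The second section gives the form of Reiter's condition that we use. In the third, each Reiter difference is written as an average of elementary tensors $x_{\al}\otimes y_{\al}$. We wish to declare all of the $x_{\al}$ and $y_{\al}$ to be small, and the danger is that this forces $\norm{1}=0$. The fourth section contains the main estimate, which excludes this: {\em the canonical trace of a product of such elements, in any order and of any length, is at most the product of their prescribed sizes.} The algebra is constructed in the fifth section, where we also obtain a norm version of (\ref{eq:fixed}). The sixth section gives some examples. In the last section, a variant of the construction shows that {\em every separable Banach algebra is isometrically isomorphic to a closed subalgebra of a contractible Banach algebra.}

By the results quoted above, our algebras must fail the approximation property, and we borrow from the known counterexamples to that property. Telescoping a sequence of averages is Enflo's device (\cite{Enflo}). Splitting each difference by means of a random partition of the characters of a group of order $3\cdot 2^{n}$ is due to Davie (\cite{Davie}), and Proposition~\ref{prop:davie} is his lemma with random phases added. The new point is that the construction can be made compatible with a multiplication.

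\section{Diagonals and Reiter's condition}

All algebras are complex. The norm of a Banach algebra is submultiplicative, but we require $\norm{1}=1$ only in \S 7. (This can always be arranged by passing to an equivalent norm.)

Let $A$ be a unital Banach algebra. The projective tensor product $A\hot A$ is an $A$-bimodule under $a(x\otimes y)b=ax\otimes yb$. Let $\pi:A\hot A\to A$ be the multiplication map. A {\em diagonal} for $A$ is an element $d\in A\hot A$ such that
\[ \pi(d)=1,\qquad ad=da\quad (a\in A). \]
It is {\em symmetric} if it is fixed by the flip $x\otimes y\mapsto y\otimes x$. A unital Banach algebra is contractible if and only if it has a diagonal (\cite{Helemskii}, \cite[\S 4.1]{Runde}), and it is then amenable.

\begin{proposition}\label{prop:reiter}
Let $\Sigma$ generate $A$ as a unital Banach algebra, and let $\{a_{n}\}$ be a sequence in $A$ in which every element of $\Sigma$ occurs infinitely often. Suppose that $d_{n}\in A\hot A$ satisfy $\pi(d_{n})=1$ and
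\begin{equation}\label{eq:reiter}
\sum_{n}\norm{d_{n+1}-d_{n}}<\infty,\qquad \norm{a_{n}d_{n+1}-d_{n}a_{n}}\to 0.
\end{equation}
Then $\{d_{n}\}$ converges in norm to a diagonal for $A$.
\end{proposition}
\begin{proof}
The first condition gives a limit $d$, and $\pi(d)=1$. For $a\in\Sigma$, let $n\to\infty$ through the indices for which $a_{n}=a$. The second condition gives $ad=da$. The elements of $A$ that commute with $d$ form a closed unital subalgebra, which is therefore $A$.
\end{proof}

\section{Splitting the Reiter differences}

We begin by fixing some constants. Let $1<p<4/3$, and let $q>4$ be the conjugate exponent. Choose $\de$ with $1/q<\de<1/4$, and put $K=200$. Choose $n_{0}\geq 2$ so large that
\begin{gather}
10\sqrt{k}\,2^{-k/4}\leq K^{-2}2^{-\de k}\qquad (k\geq n_{0}), \label{eq:n01}\\
\sum_{n\geq n_{0}}\left[2^{n}(K2^{-n})^{q}+12\cdot 2^{n}(n2^{-\de n})^{q}\right]<1. \label{eq:n02}
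\end{gather}
This is possible because $\de<1/4$ and $\de q>1$.

Let $B_{n}$ ($n\geq n_{0}$) be disjoint sets with $|B_{n}|=2^{n}$, and let $\Omega$ be their union. Put $N_{n}=3\cdot 2^{n}=|B_{n}\cup B_{n+1}|$. A {\em label} is a triple $\al=(n,\iota,\ga)$, where $n\geq n_{0}$, $\iota\in\{0,1\}$ and $\ga\in\Z/N_{n}\Z$. We call $n$ the {\em level} of $\al$.

\begin{proposition}\label{prop:davie}
There are functions $\chi_{\al}:B_{n}\cup B_{n+1}\to\T$, one for each label $\al=(n,\iota,\ga)$, with the following properties.
\begin{itemize}
\item[(i)] For fixed $n,\iota$, and for $w,w'\in B_{n}\cup B_{n+1}$,
\[ \frac{1}{N_{n}}\sum_{\ga}\ov{\chi_{(n,\iota,\ga)}(w)}\,\chi_{(n,\iota,\ga)}(w')=
\begin{cases}1&\text{if }w=w',\\ 0&\text{otherwise.}\end{cases} \]
\item[(ii)] If the levels of $\al$ and $\bt$ belong to $\{k-1,k\}$, then
\[ \Big|\sum_{w\in B_{k}}\chi_{\al}(w)\chi_{\bt}(w)\Big|\leq 10\sqrt{k2^{k}}. \]
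If also $\al\neq\bt$, then $\sum_{w\in B_{k}}\ov{\chi_{\al}(w)}\chi_{\bt}(w)$ satisfies the same bound.
\end{itemize}
\end{proposition}
\begin{proof}
We use Hoeffding's inequality (\cite[Theorems 2 and 4]{Hoeffding}). Let $S$ be a sum of $M$ random variables with values in $[-1,1]$, which are either independent with mean zero, or sampled without replacement from a population with mean zero. Then $\Pr(|S|\geq u)\leq 2e^{-u^{2}/2M}$. Treating real and imaginary parts separately, we see that such a sum of $2^{k}$ variables with values in $\T$ has modulus greater than $10\sqrt{k2^{k}}$ with probability at most $4e^{-25k}$.

Apply this to a random bijection $\sigma_{n}:B_{n}\cup B_{n+1}\to\Z/N_{n}\Z$. Since $8N_{n}e^{-25n}<1$, we can fix $\sigma_{n}$ so that
\begin{equation}\label{eq:sigma}
\Big|\sum_{w\in B_{k}}e^{2\pi i\ga\sigma_{n}(w)/N_{n}}\Big|\leq 10\sqrt{k2^{k}}\qquad (\ga\neq 0,\ k=n,n+1).
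\end{equation}
Define
\[ \chi_{(n,\iota,\ga)}(w)=\theta_{n,\iota}(w)\,e^{2\pi i\ga\sigma_{n}(w)/N_{n}}, \]
where the $\theta_{n,\iota}(w)\in\T$ are to be chosen. Any choice gives (i). If $\al\neq\bt$ have the same $n$ and $\iota$, then any choice also gives the second bound in (ii), by (\ref{eq:sigma}).

Now fix $k$, and take the $\theta_{n,\iota}(w)$ with $w\in B_{k}$ to be independent and uniformly distributed on $\T$. Each of the remaining sums in (ii) has independent terms of mean zero. There are at most $9\cdot 2^{k}$ labels involved, and so at most $162\cdot 4^{k}$ sums. Since $648\cdot 4^{k}e^{-25k}<1$, some choice satisfies all of the bounds. Different values of $k$ involve disjoint sets of the $\theta_{n,\iota}(w)$, so this can be done for every $k$.
\end{proof}

Now let $R$ be a unital algebra with elements $u_{w},v_{w}$ ($w\in\Omega$) such that $v_{w}u_{w}=1$, and let $\{a_{n}\}_{n\geq n_{0}}$ be a sequence in $R$. Our averages are
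\begin{equation}\label{eq:dn}
d_{n}=2^{-n}\sum_{w\in B_{n}}v_{w}\otimes u_{w}.
\end{equation}
Note that $\pi(d_{n})=1$. For a function $\chi$ whose domain contains $B_{k}$, put
\[ U_{k}(\chi)=2^{-k/2}\sum_{w\in B_{k}}\chi(w)u_{w},\qquad V_{k}(\chi)=2^{-k/2}\sum_{w\in B_{k}}\chi(w)v_{w}. \]
For $\al=(n,\iota,\ga)$, let $c_{\al}=1$ if $\iota=0$ and $c_{\al}=a_{n}$ if $\iota=1$. Define
\begin{equation}\label{eq:xy}
x_{\al}=c_{\al}V_{n+1}(\ov{\chi_{\al}})-V_{n}(\ov{\chi_{\al}}),\qquad
y_{\al}=U_{n+1}(\chi_{\al})+U_{n}(\chi_{\al})c_{\al}.
\end{equation}

\begin{proposition}\label{prop:split}
For each $n\geq n_{0}$,
\begin{align*}
d_{n+1}-d_{n}&=N_{n}^{-1}\sum_{\ga}x_{(n,0,\ga)}\otimes y_{(n,0,\ga)},\\
a_{n}d_{n+1}-d_{n}a_{n}&=N_{n}^{-1}\sum_{\ga}x_{(n,1,\ga)}\otimes y_{(n,1,\ga)}.
\end{align*}
\end{proposition}
\begin{proof}
Fix $n$ and $\iota$, and let $k,l\in\{n,n+1\}$. By Proposition~\ref{prop:davie}(i), the average over $\ga$ of $V_{k}(\ov{\chi_{\al}})\otimes U_{l}(\chi_{\al})$ is $d_{k}$ if $k=l$, and is $0$ otherwise. Now expand $x_{\al}\otimes y_{\al}$.
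\end{proof}

\section{An estimate for the canonical trace}

Let $G$ be the free product of copies of $\Z/2\Z$ indexed by $\Omega$. We regard $\Omega$ as the set of generators, so that $w^{2}=1$ for $w\in\Omega$. Let $\tau$ be the canonical trace on $\C G$: $\tau(1)=1$, and $\tau(g)=0$ for $g\in G\setminus\{1\}$. We apply \S 3 with $R=\C G$ and $u_{w}=v_{w}=w$, so that $U_{k}=V_{k}$. We choose
\begin{equation}\label{eq:an}
a_{n}\in\{1\}\cup\bigcup_{k<n}B_{k}
\end{equation}
in such a way that each $w\in\Omega$ occurs infinitely often.

We first recall some facts about the free cumulants $\kappa_{s}$ of $(\C G,\tau)$ (\cite[Lecture 11]{NS}). These are multilinear. Grouping the terms of the moment-cumulant formula according to the block that contains $1$ gives
\begin{equation}\label{eq:cumulant}
\tau(b_{1}\cdots b_{m})=\sum_{s\geq 1}\ \sum_{1=i_{1}<\dots<i_{s}\leq m}\kappa_{s}(b_{i_{1}},\dots,b_{i_{s}})\prod_{j=1}^{s}\tau(b_{i_{j}+1}\cdots b_{i_{j+1}-1}),
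\end{equation}
where $i_{s+1}=m+1$ and empty products are $1$. The generators $w$ are freely independent, so their mixed cumulants vanish. Hence for finite sums $\zeta_{j}=\sum_{w\in\Omega}\zeta_{j}(w)w$,
\begin{equation}\label{eq:kappa}
\kappa_{s}(\zeta_{1},\dots,\zeta_{s})=e_{s}\sum_{w\in\Omega}\zeta_{1}(w)\cdots\zeta_{s}(w),
\end{equation}
where $e_{s}$ is the $s$th free cumulant of a symmetric Bernoulli variable. We have $\sum_{s}e_{s}z^{s}=(\sqrt{1+4z^{2}}-1)/2$. In particular, $e_{s}=0$ for odd $s$, $e_{2}=1$, and $|e_{s}|\leq 2^{s}$.

We also need an elementary inequality. Put $F(m)=(m+1)^{-2}$. For $0\leq j\leq m$, one of $j+1$ and $m-j+1$ is at least $(m+2)/2$, and so
\begin{equation}\label{eq:F2}
\sum_{j=0}^{m}F(j)F(m-j)\leq \frac{8}{(m+2)^{2}}\cdot\frac{\pi^{2}}{6}\leq 14F(m+1).
\end{equation}
By induction, the $s$-fold convolution of $F$ is at most $14^{s-1}F(k+s-1)$ at $k$. So for $m\geq s\geq 1$,
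\begin{equation}\label{eq:Fs}
\sum_{m_{1}+\dots+m_{s}=m-s}F(m_{1})\cdots F(m_{s})\leq 14^{s-1}F(m-1)\leq 4\cdot 14^{s-1}F(m).
\end{equation}

Consider now the alphabet whose {\em short letters} are the $w\in\Omega$ and whose {\em long letters} are the symbols $x_{\al}$ and $y_{\al}$. Let $\mcW$ be the free monoid on this alphabet, and let $|W|$ be the number of letters in a word $W$. Each word has a value in $\C G$, given by (\ref{eq:xy}), and we write $\tau(W)$ for the trace of this value. Define a weight on the letters by
\[ \rho(w)=K,\qquad \rho(x_{\al})=\rho(y_{\al})=2^{-\de n}\quad (\al\text{ of level }n), \]
and extend $\rho$ multiplicatively to $\mcW$.

\begin{theorem}\label{th:trace}
For every $W\in\mcW$, we have $|\tau(W)|\leq\rho(W)F(|W|)$.
\end{theorem}
\begin{proof}
We use induction on the {\em size} of $W$, which is the number of its letters with the long ones counted twice. Let $m=|W|$. If $W$ has no long letters, then $|\tau(W)|\leq 1\leq K^{m}F(m)$. So suppose that $W$ has a long letter, and let $n$ be the greatest level of such a letter. Both sides of the inequality are unchanged by cyclic permutations. We may therefore assume that $W$ begins with a long letter of level $n$.

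By (\ref{eq:xy}), each long letter is the sum of two {\em branches} of the form $l\zeta r$. The {\em core} $\zeta$ is $\pm U_{k}(\chi_{\al})$ or $\pm U_{k}(\ov{\chi_{\al}})$. One of the {\em margins} $l,r$ is $1$, and the other is $1$ or $c_{\al}$. A short letter $w$ has a single branch, with core $w$ and margins $1$.

Choose a branch of each letter of $W$. Write their product as a string of cores and non-trivial margins, and use the trace property to move the left margin of the first letter to the end. Now apply (\ref{eq:cumulant}) to this string. Its first entry is a core supported in $B_{n}$ or $B_{n+1}$. By (\ref{eq:an}) and the maximality of $n$, every non-trivial margin lies in $\bigcup_{k<n}B_{k}$. So by (\ref{eq:kappa}), only cumulants whose entries are all cores can be non-zero. Summing over the choices of branches, we obtain
\begin{equation}\label{eq:rec}
\tau(W)=\sum_{W=z_{1}W_{1}\cdots z_{s}W_{s}}\ \sum_{\text{branches}}\kappa_{s}(\zeta_{1},\dots,\zeta_{s})\prod_{j=1}^{s}\tau(r_{j}W_{j}l_{j+1}).
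\end{equation}
The outer sum is over all $s\geq 2$ and all ways of writing $W$ as shown, where the $z_{j}$ are letters and the $W_{j}$ are words, possibly empty. The inner sum is over all choices of a branch $l_{j}\zeta_{j}r_{j}$ of each $z_{j}$, and $l_{s+1}=l_{1}$.

Call a decomposition of $W$ {\em matched} if $s=2$ and $\{z_{1},z_{2}\}=\{x_{\al},y_{\al}\}$ for some $\al$. We claim that its inner sum is zero. By (\ref{eq:kappa}), the cumulant is $1$ when both cores are supported in $B_{n+1}$, is $-1$ when both are supported in $B_{n}$, and is $0$ otherwise. So the inner sum is
\begin{align*}
\tau(W_{1})\tau(W_{2}c_{\al})-\tau(W_{1})\tau(c_{\al}W_{2})&\qquad\text{if }z_{1}=x_{\al},\\
\tau(W_{1}c_{\al})\tau(W_{2})-\tau(c_{\al}W_{1})\tau(W_{2})&\qquad\text{if }z_{1}=y_{\al}.
\end{align*}
Both expressions vanish because $\tau$ is a trace.

Now take a decomposition which is not matched, and a choice of branches for which the cumulant is non-zero. Then $s$ is even, and all of the cores $\zeta_{j}$ are supported in the same set $B_{k}$. Let $t\geq 1$ be the number of long letters among $z_{1},\dots,z_{s}$, and put $S=|\sum_{w}\zeta_{1}(w)\cdots\zeta_{s}(w)|$. There are three cases.
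\begin{itemize}
\item[(a)] If $t<s$, then the sum has at most one non-zero term, so that $S\leq 2^{-kt/2}$.
\item[(b)] If $t=s\geq 4$, then $S\leq 2^{k}2^{-kt/2}\leq 2^{-kt/4}$.
\item[(c)] If $t=s=2$, then $S\leq 10\sqrt{k}\,2^{-k/2}$ by Proposition~\ref{prop:davie}(ii), since the decomposition is not matched.
\end{itemize}
In every case, (\ref{eq:n01}) gives
\[ S\leq (10\sqrt{k}\,2^{-k/4})^{t}\leq K^{-2t}2^{-\de kt}. \]
The long letters among the $z_{j}$ have level $k-1$ or $k$, so $\prod_{j}\rho(z_{j})\geq K^{s-t}2^{-\de kt}$. Since $|e_{s}|\leq 2^{s}$, it follows that
\begin{equation}\label{eq:block}
K^{t}\,|\kappa_{s}(\zeta_{1},\dots,\zeta_{s})|\leq (2/K)^{s}\prod_{j=1}^{s}\rho(z_{j}).
\end{equation}

Regard $r_{j}W_{j}l_{j+1}$ as a word, by deleting trivial margins and treating the others as short letters. It has at least $|W_{j}|$ letters. Its size is less than that of $W$, since each long $z_{i}$ leaves behind at most one short letter. Altogether there are at most $t$ non-trivial margins, each of weight $K$. As $F$ is decreasing, the induction hypothesis gives
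\[ \prod_{j=1}^{s}|\tau(r_{j}W_{j}l_{j+1})|\leq K^{t}\prod_{j=1}^{s}\rho(W_{j})F(|W_{j}|). \]
There are at most $2^{s}$ choices of branches. So by (\ref{eq:block}), the inner sum in (\ref{eq:rec}) has modulus at most
\[ (4/K)^{s}\rho(W)\prod_{j=1}^{s}F(|W_{j}|). \]
A decomposition is determined by the lengths $|W_{j}|$, and these add up to $m-s$. Hence by (\ref{eq:Fs}),
\[ |\tau(W)|\leq\rho(W)F(m)\sum_{s\geq 2}4\cdot 14^{s-1}\,50^{-s}\leq\rho(W)F(m). \qedhere \]
\end{proof}

\noindent
{\bf Note} The cancellation in the matched terms is essential. Neither branch of a long letter can be made small by itself, since $\tau(U_{k}(\ov{\chi_{\al}})U_{k}(\chi_{\al}))=1$.

\section{A reflexive contractible algebra and its fixed-point property}

We keep the notation of \S 4. The averages (\ref{eq:dn}) are now
\[ d_{n}=2^{-n}\sum_{w\in B_{n}}w\otimes w^{-1}, \]
and they are fixed by the flip because $w=w^{-1}$.

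\begin{theorem}\label{th:main}
Let $1<p<4/3$. There is a Banach algebra $A$, containing $\C G$ as a dense unital subalgebra, with the following properties:
\begin{itemize}
\item[(i)] $A$ is isometric to a quotient of $\ell^{p}$;
\item[(ii)] $\{d_{n}\}$ converges in $A\hot A$ to a symmetric diagonal $d$, and $\norm{d-d_{n}}\leq 16/(n-1)$;
\item[(iii)] $\tau$ extends continuously to $A$, and $A$ is simple.
\end{itemize}
In particular, $A$ is separable, infinite-dimensional, uniformly convex, reflexive, contractible and amenable.
\end{theorem}
\begin{proof}
Define a second multiplicative weight $\omega$ on $\mcW$ by
\[ \omega(w)=2^{n}\quad (w\in B_{n}),\qquad \omega(x_{\al})=\omega(y_{\al})=1/n\quad (\al\text{ of level }n). \]
Put $\nu(W)=(|W|+1)\omega(W)$. Let $E$ be the space of functions $f:\mcW\to\C$ for which
\[ \norm{f}=2\,\norm{f\nu}_{p}<\infty. \]
Since $\mcW$ is countably infinite, $E$ is isometric to $\ell^{p}$.

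We first check, by the usual argument for weighted $\ell^{p}$-spaces, that $E$ is a Banach algebra under the convolution $(f*h)(W)=\sum_{W=YZ}f(Y)h(Z)$. If $W=YZ$, $|W|=m$ and $|Y|=j$, then
\[ \frac{\nu(W)}{\nu(Y)\nu(Z)}=\frac{m+1}{(j+1)(m-j+1)}\leq 1. \]
By (\ref{eq:F2}), the squares of these $m+1$ numbers have sum at most $14$. The same is then true of their $q$th powers. As $14^{1/q}\leq 2$, H\"older's inequality gives
\[ |(f*h)(W)|\,\nu(W)\leq 2\Big(\sum_{W=YZ}|f(Y)\nu(Y)|^{p}\,|h(Z)\nu(Z)|^{p}\Big)^{1/p}. \]
Taking $p$th powers and summing over $W$, we get $\norm{f*h}\leq\norm{f}\norm{h}$. The empty word is the identity of $E$.

Next, $B_{n}$ contains $2^{n}$ short letters, and there are $12\cdot 2^{n}$ long letters of level $n$. So (\ref{eq:n02}) says that the sum of $(\rho(z)/\omega(z))^{q}$ over all letters $z$ is less than $1$. Summing a geometric series gives
\begin{equation}\label{eq:lq}
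\sum_{W\in\mcW}\big(\rho(W)/\nu(W)\big)^{q}<\infty.
\end{equation}
By Theorem~\ref{th:trace} and H\"older's inequality, $\tilde{\tau}(f)=\sum_{W}f(W)\tau(W)$ defines a bounded functional on $E$. It is a trace on the dense subalgebra $\C\mcW$ of finitely supported functions, and hence on $E$. Therefore
\[ I=\{f\in E:\ \tilde{\tau}(f*h)=0\text{ for all }h\in E\} \]
is a closed two-sided ideal. Let $A=E/I$. Then (i) holds.

Evaluation of words is a homomorphism from $\C\mcW$ onto $\C G$. An element $f\in\C\mcW$, with value $b$, belongs to $I$ if and only if $\tau(bg)=0$ for all $g\in G$, that is, if and only if $b=0$. So the image of $\C\mcW$ in $A$ is a dense copy of $\C G$. The functional $\tilde{\tau}$ passes to $A$, where it extends $\tau$, and we call it $\tau$ again. By the definition of $I$,
\begin{equation}\label{eq:faithful}
b\in A\ \text{ and }\ \tau(bg)=0\ \text{ for all }g\in G\quad\Longrightarrow\quad b=0.
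\end{equation}

A long letter of level $n$ has norm $4/n$ in $E$. So Proposition~\ref{prop:split} gives, in $A\hot A$,
\[ \norm{d_{n+1}-d_{n}}\leq 16/n^{2},\qquad \norm{a_{n}d_{n+1}-d_{n}a_{n}}\leq 16/n^{2}. \]
Now (ii) follows from Proposition~\ref{prop:reiter} with $\Sigma=\Omega$. The limit $d$ is symmetric because each $d_{n}$ is.

It remains to prove that $A$ is simple. We use an averaging argument of the kind introduced by Powers (\cite{Powers}). By (ii), the limit
\[ Q(b)=\lim_{n}2^{-n}\sum_{w\in B_{n}}wbw \]
exists for all $b\in A$ and defines a bounded operator $Q$ on $A$, with $Q(1)=1$. Let $g,h\in G$ with $g\neq 1$. For large $n$, no $w\in B_{n}$ occurs in the reduced form of $g$ or of $h$, and then $wgwh\neq 1$. So $\tau(Q(g)h)=0$ for all $h$, and $Q(g)=0$ by (\ref{eq:faithful}). By density, $Q(b)=\tau(b)1$ for all $b\in A$.

A non-zero closed ideal is invariant under $Q$, and by (\ref{eq:faithful}) it contains some $b$ with $\tau(b)\neq 0$. It therefore contains $1$. Maximal ideals of a unital Banach algebra are closed, so $A$ is simple.
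\end{proof}

The next result is the norm version of the fixed-point property (\ref{eq:fixed}). For a left Banach $A$-module $X$, we write $T_{b}$ for the operator $\xi\mapsto b\xi$. We do not claim that the $T_{g}$ ($g\in G$) are uniformly bounded.

\begin{corollary}\label{cor:fpp}
Let $X$ be a unital left Banach $A$-module. For every $T\in B(X)$, the averages
\[ 2^{-n}\sum_{w\in B_{n}}T_{w}TT_{w^{-1}} \]
converge in norm, uniformly for $\norm{T}\leq 1$, to an operator $T_{0}$ such that $T_{g}T_{0}T_{g^{-1}}=T_{0}$ for all $g\in G$.
\end{corollary}
\begin{proof}
The formula $\Phi(b\otimes c)(T)=T_{b}TT_{c}$ defines a bounded linear map $\Phi$ from $A\hot A$ into $B(B(X))$. The $n$th average is $\Phi(d_{n})(T)$. Put $T_{0}=\Phi(d)(T)$, and use $gd=dg$.
\end{proof}

\section{Examples}

We illustrate how the algebra $A$ of Theorem~\ref{th:main} relates to the positive results quoted in \S 1.

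\medskip
\noindent
{\bf Example 1}\\
The failure of the approximation property can be seen directly in the diagonal. For $g\in G$, let $\tau_{g}(b)=\tau(bg)$. Then $(\mathrm{id}\otimes\tau_{g})(d_{n})=0$ for all large $n$, and so $(\mathrm{id}\otimes\tau_{g})(d)=0$. For any $f\in A^{*}$, the element $(f\otimes\mathrm{id})(d)$ is thus annihilated by every $\tau_{g}$, and is zero by (\ref{eq:faithful}). So $d$ vanishes in the injective tensor product of $A$ with itself, although $\pi(d)=1$.

\medskip
\noindent
{\bf Example 2}\\
The question about reflexive algebras arose in \cite{GRW} from the study of weakly compact homomorphisms defined on amenable algebras. The identity map of $A$ is such a homomorphism of infinite rank. There is even a {\em compact} one.

Let $E_{1}$ be the convolution algebra $\ell^{1}(\mcW,\rho)$. By Theorem~\ref{th:trace}, $\tilde{\tau}$ is bounded on $E_{1}$. Define an ideal $I_{1}$ of $E_{1}$ in the same way as $I$. By (\ref{eq:lq}) and H\"older's inequality, the inclusion $E\to E_{1}$ is a norm limit of finite rank maps. It takes $I$ into $I_{1}$, because $\C\mcW$ is dense in $E_{1}$. The induced homomorphism $A\to E_{1}/I_{1}$ is compact, and it is injective on $\C G$.

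\medskip
\noindent
{\bf Note} Some restriction on $p$ in Theorem~\ref{th:main} is necessary, since for $p=2$ the algebra would be a Hilbert space. Our argument does not decide the range $4/3\leq p<2$. Nor does it decide whether there is an infinite-dimensional reflexive amenable algebra which has the approximation property.

\section{Embedding in contractible algebras}

In this section we replace the involutions $w$ by creation and annihilation operators on a Fock space. The trace is lost, but the estimate corresponding to Theorem~\ref{th:trace} is simpler, and any separable algebra can be included. Adjoining an identity if necessary, we need only consider algebras with an identity of norm $1$.

\begin{theorem}\label{th:embed}
Let $D$ be a separable unital Banach algebra with $\norm{1}=1$. Then $D$ is isometrically isomorphic to a unital subalgebra of a separable Banach algebra $A_{D}$ which has a diagonal of norm $1$. Further, there is a linear projection of norm $1$ from $A_{D}$ onto $D$.
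\end{theorem}
\begin{proof}
Choose $\phi\in D^{*}$ with $\phi(1)=\norm{\phi}=1$. Using algebraic tensor products, form the vector space
\[ X=\bigoplus_{j\geq 0}(D\otimes\C\Omega)^{\otimes j}\otimes D=D\oplus(D\otimes\C\Omega\otimes X). \]
Let $D$ act on $X$ by left multiplication in the first tensor factor. For $w\in\Omega$, define linear maps $u_{w},v_{w}$ on $X$ by
\[ u_{w}\xi=1\otimes w\otimes\xi,\qquad v_{w}|_{D}=0,\qquad v_{w}(z\otimes w'\otimes\xi)=\delta_{w,w'}\phi(z)\xi, \]
where $\delta_{w,w'}$ is the Kronecker symbol. Then
\begin{equation}\label{eq:fock}
v_{w}zu_{w'}=\delta_{w,w'}\phi(z)1\qquad (z\in D).
\end{equation}
Let $R$ be the algebra generated by $D$ and these maps. For $b\in R$, let $P(b)$ be the component of the vector $b(1)$ in the summand $D$ of $X$. So $P(z)=z$ for $z\in D$.

Let $\Sigma$ consist of the $u_{w}$, the $v_{w}$ and a countable dense subset of the unit ball of $D$. Let $\{a_{n}\}$ run through $\Sigma$, taking each value infinitely often. Define $d_{n},x_{\al},y_{\al}$ by (\ref{eq:dn}) and (\ref{eq:xy}).

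We now use a new alphabet. Its letters are the $z\in D$, with weight $\norm{z}$; the $u_{w}$ and $v_{w}$, with weight $1$; and the long letters $x_{\al}$ and $y_{\al}$, with weight $2^{-\de n}$ at level $n$. Again $\rho$ is the multiplicative extension of this weight. Note that each $c_{\al}$ is a letter of weight at most $1$. We claim that for every word $W$,
\begin{equation}\label{eq:P}
\norm{P(W)}\leq\rho(W).
\end{equation}
We prove this by induction on size, with long letters counted twice as before. Call $u_{w}$ and $y_{\al}$ {\em raising} letters, and $v_{w}$ and $x_{\al}$ {\em lowering} letters.

Suppose first that some lowering letter of $W$ stands to the left of a raising letter. Then $W$ contains a segment $fz_{1}\cdots z_{j}h$, where $f$ is lowering, $h$ is raising, $j\geq 0$ and the $z_{i}$ belong to $D$. By (\ref{eq:xy}) and (\ref{eq:fock}), this segment has the value $\phi(z_{1}\cdots z_{j})fh$. We compute $fh$.
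\begin{itemize}
\item[(a)] $v_{w}u_{w'}$ is $0$ or $1$.
\item[(b)] If $\al$ has level $n$, then each of $v_{w}y_{\al}$ and $x_{\al}u_{w}$ is a multiple of $1$ or of $c_{\al}$, with coefficient of modulus at most $2^{-n/2}$.
\item[(c)] $x_{\al}y_{\al}=c_{\al}-c_{\al}=0$.
\item[(d)] If $\al\neq\bt$, then $x_{\al}y_{\bt}$ is a sum of at most two terms, one for each $B_{k}$ on which both $\chi_{\al}$ and $\chi_{\bt}$ are defined. Each term is a multiple of $1$, $c_{\al}$, $c_{\bt}$ or $c_{\al}c_{\bt}$. By Proposition~\ref{prop:davie}(ii) and (\ref{eq:n01}), its coefficient has modulus at most
\[ 10\sqrt{k}\,2^{-k/2}\leq\tfrac{1}{2}\,2^{-2\de k}\leq\tfrac{1}{2}\rho(x_{\al})\rho(y_{\bt}). \]
\end{itemize}
In each case, $fh$ is a linear combination of words of weight at most $1$ and of smaller size than $fh$, and the moduli of the coefficients have sum at most $\rho(f)\rho(h)$. Also $|\phi(z_{1}\cdots z_{j})|\leq\prod_{i}\norm{z_{i}}$. So (\ref{eq:P}) follows from the induction hypothesis.

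Now suppose that all raising letters of $W$ precede all lowering letters. If there is a lowering letter, then the last one is followed only by elements of $D$. Since lowering letters vanish on the summand $D$, we have $W(1)=0$. If there is a raising letter but no lowering letter, then the first raising letter is preceded only by elements of $D$. So $W(1)\in D\otimes\C\Omega\otimes X$, and $P(W)=0$. If there are neither, then $P(W)$ is the product of the letters of $W$ in $D$. This proves (\ref{eq:P}).

For $b\in R$, let $\norm{b}'$ be the infimum of $\sum_{i}|\lambda_{i}|\rho(W_{i})$ over all ways of writing $b$ as a finite linear combination $\sum_{i}\lambda_{i}W_{i}$ of values of words. This is a submultiplicative seminorm. Let $A_{D}$ be the Banach algebra obtained by factoring out its kernel and completing. By (\ref{eq:P}), $\norm{P(b)}\leq\norm{b}'$ for $b\in R$. For $z\in D$, we then have
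\[ \norm{z}=\norm{P(z)}\leq\norm{z}'\leq\norm{z}. \]
So $D$ embeds isometrically in $A_{D}$, and $P$ induces a projection of norm $1$ onto it.

The countable set $\Sigma$ generates $A_{D}$, which is therefore separable. By Proposition~\ref{prop:split}, both norms in (\ref{eq:reiter}) are at most $2^{-2\de n}$. Hence $\{d_{n}\}$ converges to a diagonal $d$, by Proposition~\ref{prop:reiter}. Finally, $\norm{d_{n}}\leq 1$ for every $n$ and $\pi(d)=1$, so $\norm{d}=1$.
\end{proof}

\begin{corollary}
Every separable Banach space is isometric to a subspace of a contractible Banach algebra which is the range of a projection of norm $1$.
\end{corollary}
\begin{proof}
Give the space the zero product, adjoin an identity with the $\ell^{1}$-sum norm, and apply Theorem~\ref{th:embed}.
\end{proof}

\end{document}
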